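\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=30truemm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\O{\mathcal{O}}
\def\P{\mathbb{P}}
\def\A{\mathbb{A}}
\def\Z{\mathbb{Z}}
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}
\def\C{\mathcal{C}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rank}

\title{Semistable alterations of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over an algebraically closed field of any characteristic, every variety has a smooth alteration whose degree is bounded in terms of the dimension alone. The alteration can be chosen birational to a tower of semistable families of curves.
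\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

De Jong's theorem on alterations \cite{dJ1}, \cite{dJ2} is the standard substitute for resolution of singularities in positive characteristic. Its proof fibers a variety in curves, makes the family semistable by a base change, and repeats this on the base. The same induction underlies semistable reduction over higher dimensional bases, due to Abramovich--Karu \cite{AK} and Adiprasito--Liu--Temkin \cite{ALT}, and its complex analytic version, due to Enokizono--Hashizume \cite{EH}.

The degree of de Jong's alteration depends on the curves used, and hence on the variety. In characteristic $p$, Gabber \cite{ILO} made this degree prime to a given prime $\ell\neq p$, and Temkin \cite{Tem} made it a power of $p$. These theorems control the prime factors of the degree, but not its size. Degree one is possible in characteristic $0$ \cite{Hir} and in dimension at most three \cite{CP}. We prove a bound which depends neither on the variety nor on the characteristic:

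\begin{thm}[Simplified version of Theorem~\ref{main}]\label{intromain}
For every $n$ there is an integer $d(n)$ with the following property. Let $X$ be a variety of dimension $n$ over an algebraically closed field, and let $Z\subsetneq X$ be a closed subset. Then there is a projective, generically \'etale alteration $X'\to X$ of degree at most $d(n)$ such that $X'$ is smooth and the inverse image of $Z$ is a simple normal crossing divisor. If $X$ is projective, then $X'$ can be taken to be a resolution of a semistable tower which maps to $X$.
\end{thm}

Here a \emph{semistable tower} is a sequence $X_n\to\cdots\to X_1\to X_0=\Spec k$ of families of nodal curves, each of which degenerates only over the boundary of the previous one (Definition~\ref{tower}). The assertion about towers has content in characteristic $0$ as well. When the characteristic exceeds the bound, the base changes in the proof are tame, and the method of Abramovich--de Jong \cite{AdJ} removes them. This gives a by-product:

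\begin{thm}\label{largep}
In Theorem~\ref{intromain}, suppose that the characteristic is larger than $d(n)$. Then there is a projective birational morphism $X'\to X$ such that $X'$ is smooth and the inverse image of $Z$ is a simple normal crossing divisor.
\end{thm}

In \cite{AdJ}, the corresponding bound on the characteristic depends on $(X,Z)$.

A given family of curves may need a base change of arbitrarily large degree, so the family has to be chosen well. The proof has three steps.

First, we find a modification $\Gamma\to X$ whose singularities have bounded multiplicity and a discriminant of bounded multiplicity. We start from Albanese's method of projecting from singular points \cite{Alb}. As developed by Artin and Abhyankar, it gives a variety birational to $X$ with multiplicities at most $n!$ (see \cite{Abh}, \cite[\S2.5]{Kol}). That variety need not map to $X$, and a bound on multiplicities does not control wild ramification. We instead minimize a function of a linear system $|M|$ with two further ingredients. Mixed intersection numbers with an ample divisor on $X$ force the minimizer to map to $X$. The number $h^0(tM)$, for a fixed large $t$, forces it to have enough functions of low order to bound a discriminant, even in the wild case. Comparing multiplicity with colength in this way is an idea from Mumford's work on local stability \cite{Mum}.

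Second, we show that in a general fibration of $\Gamma$ by curves of high degree, every fiber differs from a smooth curve by a bounded amount, although the genus is unbounded.

Third, we compactify this family in the stack of stable maps, as in \cite{AO}. The resulting stack has stabilizers of bounded order, and we construct a vector bundle of bounded rank on which they act faithfully. The slicing argument of Kresch--Vistoli \cite{KV} then covers the stack by a variety, with bounded degree. This takes the place of the level structures in \cite{dJ1} and of Kawamata's covering trick in \cite{EH}.

We do not prove that our morphisms are \'etale over the smooth locus of $X\setminus Z$, and we do not optimize $d(n)$. We also do not treat the relative problem:

\begin{ques}
Let $X\to B$ be a projective morphism of relative dimension $n$. After an alteration of $B$, does $X$ have a semistable alteration of degree bounded in terms of $n$, in every residue characteristic?
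\end{ques}

Section~\ref{sec2} collects lemmas on multiplicities, coverings of stacks and nodal curves. The modification $\Gamma$ is constructed in Section~\ref{sec3}, and the family of curves in Section~\ref{sec4}. The main theorems are proved in Section~\ref{sec5}.

\section{Preliminaries}\label{sec2}

We work over an algebraically closed field $k$ of characteristic $p\ge0$. Varieties are integral and separated, and points are closed unless they are called generic. An \emph{alteration} is a proper, surjective, generically finite morphism of varieties. Until Section~\ref{sec5} we fix $n\ge2$. A number is \emph{bounded} if it is at most a constant depending only on $n$, and in particular not on $k$.

\subsection{Local intersection numbers}

Let $\Gamma$ be a normal variety of dimension $n$ and $D$ a reduced Weil divisor on it. For a tuple $f=(f_1,\dots,f_n)$ of regular functions, put $f'=(f_1,\dots,f_{n-1})$ and $df=df_1\wedge\cdots\wedge df_n$. If $df\ne0$, its divisor $R_f$ is an effective Weil divisor.

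Suppose that $f'(x)=0$. Let $\Xi=\sum a_i\Xi_i$ be a Weil divisor whose support meets $\{f'=0\}$ in at most the point $x$, near $x$. We write
\[
(\Xi\cdot f')_x=\sum_{\Xi_i\ni x}a_i\,e(f';\O_{\Xi_i,x}),
\]
where $e$ is the Samuel multiplicity. We use the associativity and projection formulas for these numbers freely (see \cite[Chapter~7]{Ful}).

\begin{defn}
If $f(x)=0$, put $\nu_x(f)=((R_f+D)\cdot f')_x$. We set $\nu_x(f)=\infty$ if $df=0$ or if this intersection has positive dimension at $x$.
\end{defn}

\begin{lem}[Semicontinuity]\label{semicont}
Let $U\subseteq\Gamma$ be open. Let $H\subseteq\O(U)$ be a finite dimensional subspace with $df\neq0$ for some $f\in H^n$. Then $\nu_x(f)$ is upper semicontinuous on $\{(x,f)\in U\times H^n\mid f(x)=0\}$.
\end{lem}

\begin{proof}
Let $\mathcal R$ be the sum of $D\times H^n$ and the closure in $U\times H^n$ of the divisor of the universal form $df$ on $U_{\mathrm{sm}}\times H^n$. Consider
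\[
\Psi\colon\mathcal R\to\A^{n-1}\times H^n,\qquad (x,f)\mapsto(f'(x),f).
\]
The target is smooth, of the same dimension as $\mathcal R$. Hence the local degree of the cycle $\mathcal R$ under $\Psi$ is upper semicontinuous, if we set it equal to $\infty$ where $\Psi$ is not quasi-finite and to $0$ off $\mathcal R$. We claim that this degree is $\nu_x(f)$.

If $df=0$, then $\mathcal R\supseteq U\times\{f\}$ and both numbers are infinite. Otherwise every component of $\mathcal R\cap(U\times\{f\})$ has dimension $n-1$, and so meets $U_{\mathrm{sm}}$. Thus $\mathcal R$ specializes to the cycle $R_f+D$, and the claim follows from associativity.
\end{proof}

\begin{defn}[Good and bad points]
Let $C\subseteq\Gamma$ be the zero scheme of $n-1$ sections of a line bundle. A point $x\in C$ is \emph{good} if $C$ is smooth of dimension one at $x$, and either $x\notin D$ or $C\cap D$ is the reduced point $x$ near $x$. Otherwise $x$ is \emph{bad}. Note that $\Gamma$ is smooth at a good point.
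\end{defn}

\begin{lem}[Adjunction]\label{adjunction}
Let $\Gamma$ be projective, and let $C$ be cut out by sections $w_1,\dots,w_{n-1}$ of a line bundle $L$. Assume that $C$ has finitely many bad points. For each of them, let $f^x$ be an $n$-tuple vanishing at $x$ whose first $n-1$ entries are the $w_i$ in a local trivialization of $L$. Let $g_j$ be the genera of the components of the normalization $\widetilde C$, and let $N_0$ be the number of good points of $C$ on $D$. Then
\[
(K_\Gamma+(n-1)L+D)\cdot L^{n-1}\le\sum_j(2g_j-2)+N_0+\sum_{x\text{ bad}}\nu_x(f^x).
\]
\end{lem}

\begin{proof}
We may assume that all $\nu_x(f^x)$ are finite. Choose a rational section $\omega$ of $\O(K_\Gamma)\otimes L^{n-1}$ which is a generator at the generic points of $C$. Its residue $\omega_C$ is a rational $1$-form on $\widetilde C$. We compare the local contributions to $\dv(\omega)\cdot L^{n-1}$ and to $\deg\dv(\omega_C)$. They agree at good points.

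At a bad point $x$, put $f=f^x$ and write $\omega=(a/b)\,df$ in the given trivialization. We can take $a,b\in\O_{\Gamma,x}$ vanishing on no component of $C$ through $x$. By associativity, $(\dv(a)\cdot f')_x$ is the sum of the orders of $a$ at the points of $\widetilde C$ over $x$, and likewise for $b$. Since $\omega_C=\pm(a/b)\,df_n$, we get
\[
(\dv(\omega)\cdot f')_x-\sum_{\tilde x\mapsto x}\ord_{\tilde x}\omega_C
=(R_f\cdot f')_x-\sum_{\tilde x\mapsto x}\ord_{\tilde x}df_n\le(R_f\cdot f')_x .
\]
Now add the equality $D\cdot L^{n-1}=N_0+\sum_{x\text{ bad}}(D\cdot (f^x)')_x$.
\end{proof}

\subsection{Normalized blow-ups}\label{blowups}

Let $I\subsetneq\O_\Gamma$ be an ideal sheaf with finite zero set. Let $\beta\colon\Gamma'\to\Gamma$ be its normalized blow-up, and write $I\O_{\Gamma'}=\O(-E)$. Put
\[
F_j=\beta_*\O(-jE),\qquad \O_E(1)=\O(-E)|_E,\qquad e=E\cdot(-E)^{n-1}.
\]
Thus $e$ is the sum of the Samuel multiplicities of $I$. Choose sections $x_1,\dots,x_n$ of $I$, near its zero set, which generate $\O_E(1)$. They define a finite morphism $\pi\colon E\to\P^{n-1}$. Since $\Gamma'$ is normal, $E$ has no embedded points, so $\pi_*\O_E$ is torsion free of rank $e$.

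The inclusions $F_j/F_{j+1}\subseteq H^0(E,\O_E(j))$ give maps $(F_j/F_{j+1})\otimes\O(-j)\to\pi_*\O_E$. For $t\ge1$, let $\mathcal G_t$ be the sum of their images for $0\le j<t$, and put
\[
r_t=\rk\mathcal G_t\le e.
\]

\begin{lem}\label{colength}
We have $\length(\O_\Gamma/F_t)\le r_t\binom{t+n-1}{n}$.
\end{lem}

\begin{proof}
Let $\Lambda_1\subset\cdots\subset\Lambda_{n-1}$ be the generic flag of linear subspaces of $\P^{n-1}$, defined over the function field of the flag variety, with $\dim\Lambda_i=i$. Each morphism $\Lambda_i\to\P^{n-1}$ is a localization of a smooth morphism. Pullback to $\Lambda_i$ is therefore exact, and it preserves torsion free sheaves and reduced algebras.

We first show that $H^0(\Lambda_1,\pi_*\O_E(-1))=0$. Let $a$ be a common multiple of the multiplicities of $E$. For $\theta\in\frac1a\Z$, put
\[
\mathcal Q_\theta=\O(-\lceil\theta E\rceil)\big/\O(-\lceil(\theta+\tfrac1a)E\rceil).
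\]
Then $\mathcal Q_0=\O_{E_{\mathrm{red}}}$ and $\mathcal Q_{\theta+1}=\mathcal Q_\theta(1)$. A nonzero local section of $\mathcal Q_\theta$ has order exactly $\theta\ord_{E_i}E$ along some component $E_i$, so its powers are nonzero. Hence the graded algebra $\bigoplus_\theta\pi_*\mathcal Q_\theta$ is reduced, and so is its pullback to $\Lambda_1$.

For $\theta<0$, the $a$-th power of a section of $\pi_*\mathcal Q_\theta$ on $\Lambda_1$ is a section of an anti-ample line bundle on the reduced projective curve $E_{\mathrm{red}}\times_{\P^{n-1}}\Lambda_1$. Thus the section is zero. The sheaf $\O_E(-1)$ is filtered by the $\mathcal Q_\theta$ with $-1\le\theta<0$, which proves the vanishing.

Consequently $\mathcal G_t|_{\Lambda_1}$ is a sum of $r_t$ line bundles of degree at most $0$. The restriction sequences for $\Lambda_{i-1}\subset\Lambda_i$ show, by induction on $i$, that $h^0(\Lambda_i,\mathcal G_t(j))$ vanishes for $j<0$ and is at most $r_t\binom{j+i}{i}$ for $j\ge0$. Therefore
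\[
\length(\O_\Gamma/F_t)\le\sum_{j=0}^{t-1}h^0(\P^{n-1},\mathcal G_t(j))\le r_t\binom{t+n-1}{n}.\qedhere
\]
\end{proof}

\subsection{Coverings of stacks}

The next lemma is a quantitative form of the construction in \cite{KV}. The stabilizers may have order divisible by $p$.

\begin{lem}[Coverings of bounded degree]\label{cover}
Let $\Y$ be an integral proper Deligne--Mumford stack of dimension $r$, with projective coarse space and trivial generic stabilizer. Assume that all stabilizers have order at most $s$, and that they act faithfully on the fibers of a vector bundle $\mathcal F$ of rank at most $h$. Then there is a surjective, generically \'etale morphism from a projective variety to $\Y$ of degree at most $(s!)^{(r+1)(h+1)}$.
\end{lem}

\begin{proof}
Let $\mathcal P\to\Y$ be the projective bundle of lines in $(\mathcal F\oplus\O)^{\oplus(r+1)}$, and let $u$ be its relative dimension. A nontrivial element of a stabilizer does not act on $\mathcal F\oplus\O$ as a scalar. Its fixed locus in the fiber of $\mathcal P$ thus has codimension at least $r+1$. So the closed locus $\mathcal S\subseteq\mathcal P$ of points with nontrivial stabilizer has dimension less than $u$.

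Let $\kappa\colon\mathcal P\to\overline Y$ be the morphism to the coarse space of $\Y$. We claim that $\kappa^*\kappa_*\O(s!)\to\O(s!)$ is surjective. \'Etale locally on $\overline Y$ near a point $y$, we have $\Y=[\Spec R/G]$, where $G$ is the stabilizer of $y$ \cite[Lemma~2.2.3]{AV}. Given a point of the fiber over $y$, choose a linear form over $R$ which vanishes nowhere on its $G$-orbit. The product of the $G$-translates of this form, raised to the power $s!/|G|$, is an invariant section of $\O(s!)$ not vanishing at the point. This proves the claim.

Choose a line bundle $A$ on $\overline Y$ such that $\kappa_*\O(s!)\otimes A$ is globally generated. Then $\O(s!)\otimes\kappa^*A$ is globally generated. Its sections restrict onto all forms of degree $s!$ on the fiber over a fixed general point $y_0$. The common zero locus of $u$ general sections misses $\mathcal S$ and meets this fiber transversally. It is therefore a proper algebraic space, finite \'etale of degree $(s!)^u$ over a neighbourhood of $y_0$. Take a component dominating $\Y$ and apply Chow's lemma.
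\end{proof}

\subsection{Families of nodal curves}

\begin{defn}[Semistable tower]\label{tower}
A \emph{marked nodal curve} over a variety $S$ is a flat projective morphism $q\colon C\to S$ whose fibers are connected nodal curves, together with a divisor $H$ in the smooth locus of $q$ which is finite \'etale over $S$. A \emph{semistable tower} is a sequence of marked nodal curves $(q_i\colon X_i\to X_{i-1},H_i)$, for $1\le i\le n$, with $X_0=\Spec k$, such that each $q_i$ is smooth over $X_{i-1}\setminus\Delta_{i-1}$. Here $\Delta_0=\emptyset$ and $\Delta_i=q_i^{-1}(\Delta_{i-1})\cup H_i$.
\end{defn}

We call a pair $(S,\Delta)$ \emph{toroidal} if it is log regular for the \'etale log structure of functions invertible off $\Delta$. We use the following known results.

\begin{thm}\label{toroidal}
Let $(S,\Delta)$ be a toroidal pair with $S$ a projective variety.
\begin{enumerate}
\item \textup{(\cite[Exp.~VI, 1.9]{ILO})} If $(q\colon C\to S,H)$ is a marked nodal curve which is smooth over $S\setminus\Delta$, then $(C,q^{-1}(\Delta)\cup H)$ is toroidal.
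\item \textup{(\cite[Theorem~5.10]{Niz}, followed by blow-ups of strata)} There is a birational morphism $S'\to S$ from a smooth projective variety such that the inverse image of $\Delta$ is a simple normal crossing divisor.
\item \textup{(Gabber, \cite[Exp.~VIII, 1.1 and Exp.~VI, 3.2]{ILO})} Let a finite group $G$ of order invertible in $k$ act faithfully on $(S,\Delta)$. Then there are an equivariant projective birational morphism $S'\to S$ and an invariant divisor $\Delta'$, containing the inverse image of $\Delta$, such that $(S'/G,\Delta'/G)$ is toroidal.
\end{enumerate}
\end{thm}

\section{Modifications with bounded singularities}\label{sec3}

Let $D$ be a reduced divisor on a normal variety $\Gamma$ of dimension $n$. A system of parameters $f$ at $x\in\Gamma$ gives a finite extension of normal domains $k[[f_1,\dots,f_n]]\subseteq\widehat\O_{\Gamma,x}$. Denote its degree by $\deg_xf$. If $df\ne0$, the pushforward of $R_f+D$ from $\Spec\widehat\O_{\Gamma,x}$ is the divisor of a power series $\Theta_f$. We write $\ord\Theta_f$ for its multiplicity at the origin.

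\begin{thm}[Bounded singularities]\label{bounded}
There is a constant $T_0=T_0(n)$ with the following property. Let $X$ be a projective variety of dimension $n$, and let $Z$ be the support of an effective Cartier divisor. Then there is a birational morphism $\Gamma\to X$ from a normal projective variety such that the following holds, with $D$ the reduced inverse image of $Z$.

For every affine open set $U\subseteq\Gamma$ and every $x\in U$, there is a system of parameters $f\in\O(U)^n$ at $x$ with
\[
df\ne0,\qquad \deg_xf\le T_0,\qquad \ord\Theta_f\le T_0 .
\]
\end{thm}

We begin with a local criterion. In the notation of \S\ref{blowups}, let $e_D$ be the sum of the Samuel multiplicities of $I$ on the components of $D$.

\begin{lem}\label{disc}
Assume that $r_t=e$. Let $x$ be a zero of $I$ and $U$ an affine neighbourhood of $x$. Then there is a system of parameters $f\in\O(U)^n$ at $x$ with $df\neq0$,
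\[
\deg_xf\le t^ne\qquad\text{and}\qquad\ord\Theta_f\le t^{2n}e^2+t^{n-1}e_D .
\]
\end{lem}

\begin{proof}
Both $\pi_*\O_E$ and $\mathcal G_t$ are direct sums over the zeros of $I$, so we may assume that $x$ is the only zero. Let $W\subseteq(F_t)_x$ be the vector space spanned by
\begin{itemize}
\item the monomials of degrees $t$ and $t+1$ in $x_1,\dots,x_n$, and
\item the elements $x_1^{t-j}v$, where $0\le j<t$ and $v$ runs over lifts of a basis of $F_j/F_{j+1}$.
\end{itemize}
The space $W$ generates $\O(-tE)$, so it defines a morphism $\psi$ from a neighbourhood of $E$ to a projective space. Its restriction to $E$ is finite.

The ratios $w/x_1^t$, for $w\in W$, include the $x_i/x_1$. Since $r_t=e$, they also span the total ring of fractions of $E$ over $k(\P^{n-1})$. Finally, they include $x_1$, which is an equation of $E$ at its generic points. It follows that $\psi$ maps $E_{\mathrm{red}}$ birationally onto its image, and that $\psi$ is unramified at the generic points of $E$. Multiplying $W$ by a unit does not change $\psi$, so we may assume that $W\subseteq\O(U)$.

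Choose $f_1,\dots,f_{n-1}\in W$ general. As sections of $\O(-tE)$, they cut $E_{\mathrm{red}}$ transversally in finitely many points $p_l$. At these points $\Gamma'$ and $E_{\mathrm{red}}$ are smooth and $\psi$ is unramified, and the points $\psi(p_l)$ are distinct. Over $\widehat\O=\widehat\O_{\Gamma,x}$, the zero scheme of these sections is therefore a disjoint union of smooth branches $C_l=\Spec k[[\tau_l]]$, transversal to $E_{\mathrm{red}}$.

Let $b_l$ be the multiplicity of $tE$ at $p_l$. Every element of $W$ has order at least $b_l$ on $C_l$. Both orders $b_l$ and $b_l+1$ occur, because $\psi$ is unramified. Hence a general $f_n\in W$ has nonzero coefficients of $\tau_l^{b_l}$ and $\tau_l^{b_l+1}$ for all $l$. One of these two exponents is nonzero in $k$, so
\[
\ord_{C_l}f_n=b_l,\qquad\ord_{C_l}df_n\le b_l.
\]
The functions $f_1,\dots,f_n$ generate $\O(-tE)$ along $E$. So they form a system of parameters at $x$ with the same integral closure as $I^t$, and
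\[
\delta:=\deg_xf=\sum_lb_l=t^ne.
\]

For a general $z\in W$, the function $z/f_n$ takes distinct values at the $p_l$ and is unramified on each $C_l$. It thus generates $\prod_lk[[\tau_l]]$ as a $k[[f_n]]$-algebra. Its discriminant has order $\sum_l\ord_{C_l}df_n\le\delta$. So the discriminant of $z$ in this algebra has order at most $\delta(\delta-1)+\delta=\delta^2$.

Let $\Delta\in k[[f_1,\dots,f_n]]$ be the discriminant of the characteristic polynomial of $z\in\widehat\O$. The fiber of $\widehat\O$ over the prime $(f_1,\dots,f_{n-1})$ is $\prod_lk((\tau_l))$. In particular $\widehat\O$ is regular, hence free, over this prime. It follows that $\Delta(0,\dots,0,f_n)$ is the discriminant just computed. Thus $\Delta\ne0$, so $df\ne0$, and $\ord\Delta\le\delta^2$.

In codimension one, $R_f$ is the divisor of the different. Its pushforward is the discriminant divisor of the extension, which is at most $\dv\Delta$. The pushforward of $D$ has multiplicity $t^{n-1}e_D$, by the projection formula. This gives the bound on $\ord\Theta_f$.
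\end{proof}

\begin{proof}[Proof of Theorem~\ref{bounded}]
Put $\eta=1/(8\,n!)$ and $\gamma=\eta/(4n)$. Fix $t=t(n)$ such that
\begin{equation}\label{choicet}
\frac{n!}{t^n}\binom{t+n-1}{n}\le1+\frac\eta4 .
\end{equation}
We may assume that $X$ is normal. Let $A$ be a very ample divisor on $X$, and let $m$ be a large integer. The implied constants in $O(\cdot)$ below depend only on $X$, $Z$ and $A$.

\smallskip
\noindent\emph{Step 1: The function to be minimized.}
Call a subspace $V\subseteq H^0(X,mA)$ \emph{admissible} if it defines a generically finite rational map. Let $\Gamma_V$ be the normalization of the image of this map in the field $k(X)$. It is a normal projective variety birational to $X$. The pullback $M_V$ of the hyperplane class is ample and generated by $V$. Let $D_V$ be the sum of the prime divisors of $\Gamma_V$ whose centers on $X$ lie in $Z$. Put
\[
a(V)=\sum_{j=1}^{n-1}(mA)^j\cdot M_V^{n-j}\ge0,
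\]
computed on any projective model dominating $X$ and $\Gamma_V$. Define
\[
\Phi(V)=(1+\eta)M_V^n+\gamma\,D_V\cdot M_V^{n-1}+\gamma\,a(V)-\frac{n!}{t^n}h^0(\Gamma_V,tM_V)-\frac12\dim V .
\]
Since $H^0(\Gamma_V,tM_V)\subseteq H^0(X,tmA)$, the function $\Phi$ is bounded below. Its values have a common denominator, so it attains its minimum. Fix a minimizer $V$, and write $\Gamma$, $M$, $D$ for $\Gamma_V$, $M_V$, $D_V$.

For the complete linear system, asymptotic Riemann--Roch gives
\[
\Phi(H^0(X,mA))=\Bigl(\eta+(n-1)\gamma-\frac1{2\,n!}\Bigr)m^nA^n+O(m^{n-1}).
\]
Hence, for large $m$,
\begin{equation}\label{negative}
\Phi(V)\le-\frac{m^nA^n}{4\,n!}.
\end{equation}

\smallskip
\noindent\emph{Step 2: Projection from a point.}
Let $x\in\Gamma$, and let $V'\subset V$ be the hyperplane of sections vanishing at $x$. Its base ideal $I$ on $\Gamma$ has finite zero set. We use the notation of \S\ref{blowups}. The divisor $M'=M-E$ on $\Gamma'$ is generated by $V'$, and $M'^n=M^n-e$. By Lemma~\ref{colength} and \eqref{choicet},
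\begin{equation}\label{hdrop}
\frac{n!}{t^n}\bigl(h^0(\Gamma,tM)-h^0(\Gamma',tM')\bigr)\le\Bigl(1+\frac\eta4\Bigr)r_t .
\end{equation}

We claim that $V'$ is admissible. Suppose that a subspace of $H^0(X,lA)$ defines a map with image of dimension less than $n$. A general member of $|A|$ dominates this image, so no nonzero section in the subspace vanishes on that member. The dimension of the subspace is therefore at most $h^0(lA)-h^0((l-1)A)=O(l^{n-1})$.

If $V'$ is not admissible, then $M'^n=0$, and this bound applies to both $V'$ and $H^0(\Gamma',tM')$. Since $M^n=e\ge r_t$, inequality \eqref{hdrop} gives $\Phi(V)\ge-O(m^{n-1})$. For large $m$ this contradicts \eqref{negative}, and the claim follows. In particular, there is a birational morphism $\Gamma'\to\Gamma_{V'}$ which pulls $M_{V'}$ back to $M'$.

A prime divisor of $\Gamma'$ with center in $Z$ is a component either of $E$ or of the strict transform of $D$. Since $M'$ is nef and $E\cdot M'^{n-1}=e$, we obtain
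\begin{equation}\label{Ddrop}
D\cdot M^{n-1}-D_{V'}\cdot M_{V'}^{n-1}\ge e_D-e .
\end{equation}

Let $G$ be the normalized graph of $\Gamma'\dashrightarrow X$, and let $E_G$ be the pullback of $E$ to $G$. As $M$ is trivial on $E_G$,
\begin{equation}\label{adrop}
\alpha:=a(V)-a(V')=\sum_{j=1}^{n-1}m^j\,\bigl(A^j\cdot M'^{\,n-1-j}\cdot E_G\bigr).
\end{equation}
The intersection numbers in this sum are nonnegative integers.

\smallskip
\noindent\emph{Step 3: Consequences of minimality.}
Combining $\Phi(V)\le\Phi(V')$ with \eqref{hdrop} and \eqref{Ddrop} gives
\[
(1+\eta-\gamma)e+\gamma e_D+\gamma\alpha\le\Bigl(1+\frac\eta4\Bigr)r_t+\frac12 .
\]
Since $\gamma\le\eta/4$, this is impossible if $r_t\le e-1$. Thus $r_t=e$, and we get $\frac\eta2e+\gamma e_D+\gamma\alpha\le\frac12$. In summary,
\begin{equation}\label{outcome}
r_t=e,\qquad e\le8\,n!,\qquad e_D\le\frac1{2\gamma},\qquad\alpha\le\frac1{2\gamma}.
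\end{equation}

We may assume that $m>1/(2\gamma)$. Then every term of \eqref{adrop} vanishes, so
\[
A\cdot(A+M')^{n-2}\cdot E_G=0.
\]
The divisor $A+M'$ is ample on $E_G$, because $E_G\to E\times X$ is finite. Hence every component of $E_G$ maps to a point of $X$. This shows that the graph of $\Gamma\dashrightarrow X$ has a finite fiber over $x$. The point $x$ was arbitrary and $\Gamma$ is normal, so $\Gamma\to X$ is a morphism by Zariski's main theorem.

The inverse image of $Z$ has pure codimension one, and so it equals $D$. The theorem now follows from \eqref{outcome} and Lemma~\ref{disc}, with $T_0=t^{2n}(8\,n!)^2+t^{n-1}/(2\gamma)$.
\end{proof}

\section{Semistable reduction for curves}\label{sec4}

In this section $(\Gamma,D)$ satisfies the conclusion of Theorem~\ref{bounded}, and $Y=\P^{n-1}$. Given sections $w_1,\dots,w_n$ of a line bundle on $\Gamma$, put
\[
\X=\{(x,y)\in\Gamma\times Y\mid y_jw_i(x)=y_iw_j(x)\text{ for all }i,j\}.
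\]
We write $C_y\subseteq\Gamma$ for the fiber of $\X$ over $y$. If $y_j=1$, it is cut out by the $n-1$ sections $w_i-y_iw_j$ with $i\neq j$.

\begin{thm}[Bounded semistable reduction for curves]\label{curves}
There is an integer $c(n)$ with the following property. There are sections $w_1,\dots,w_n$ of a very ample line bundle on $\Gamma$ such that:
\begin{enumerate}
\item[(i)] $\X$ is a variety and $\X\to\Gamma$ is birational.
\item[(ii)] Over a dense open set $Y^\circ\subseteq Y$, the curves $C_y$ are smooth and connected, and they meet $D$ transversally.
\item[(iii)] There is a generically \'etale alteration $Y'\to Y$ of degree at most $c(n)$, with $Y'$ projective, such that the pullback of $(C_y,C_y\cap D)_{y\in Y^\circ}$ extends to a marked nodal curve over $Y'$ with a stable map to $\Gamma$.
\end{enumerate}
\end{thm}

We first bound the degenerations which occur in a general family.

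\begin{lem}\label{test}
Put $T_1=n(2n+2)^nT_0$. Let $U\subseteq\Gamma$ be affine open and $x\in U$. Then there is an $(n+1)$-dimensional vector space of tuples in $\O(U)^n$ vanishing at $x$, such that every nonzero member $g$ satisfies $\nu_x(g)\le T_1$.
\end{lem}

\begin{proof}
Take $f$ as in Theorem~\ref{bounded}. Choose integers $1\le d_0<\cdots<d_n\le2n+2$ which are nonzero in $k$. For each $j$, let $P^{(j)}$ be a general $n$-tuple of forms of degree $d_j$ in $n$ variables. Its first $n-1$ entries cut out a finite reduced subscheme of $\P^{n-1}$. Neither its last entry nor the initial form of $\Theta_f$ vanishes at a point of this subscheme. By Euler's identity, the Jacobian determinant $\Jac P^{(j)}$ does not vanish there either.

Consider the tuples $g=P(f)$ with $P=\sum\lambda_jP^{(j)}$. Let $j$ be minimal with $\lambda_j\ne0$, and put $d=d_j$. We have $R_g=R_f+\dv((\Jac P)(f))$. The projection formula gives
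\[
\nu_x(g)=e(P_1,\dots,P_{n-1},\Theta_f)+\deg_xf\cdot e(P_1,\dots,P_{n-1},\Jac P),
\]
where the multiplicities are taken in a power series ring in $n$ variables. In each term the initial forms have no common zero in $\P^{n-1}$, so the multiplicity is the product of the orders. Hence
\[
\nu_x(g)\le d^{n-1}T_0\bigl(1+n(d-1)\bigr)\le T_1.\qedhere
\]
\end{proof}

\begin{prop}\label{fibration}
There are a very ample line bundle $L$ on $\Gamma$ and sections $w_1,\dots,w_n$ of $L$ such that:
\begin{enumerate}
\item[(i)] Their common zero scheme is finite, reduced and contained in $\Gamma_{\mathrm{sm}}\setminus D$.
\item[(ii)] A general $C_y$ is connected and has no bad points.
\item[(iii)] Every $C_y$ has at most $n-1$ bad points. At each of them, there is a tuple $f^x$ as in Lemma~\ref{adjunction} with $\nu_x(f^x)\le T_1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $L_0$ be very ample. Put $L=L_0^m$ for large $m$, and $H=H^0(\Gamma,L)$. General sections satisfy (i) and (ii) by Bertini's theorem. We will show that the tuples in $H^{n-1}$ which violate (iii) lie in a constructible set of codimension at least $n$. This suffices. Indeed, for each standard chart of $Y$, the map
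\[
\A^{n-1}\times H^n\to H^{n-1},\qquad(y,w)\mapsto(w_i-y_iw_j)_{i\ne j},
\]
is smooth. The inverse image of a set of codimension at least $n$ thus does not dominate $H^n$.

We first count bad points. If $x$ is bad, then the $n-1$ sections vanish at $x$, and we are in one of three cases.
\begin{itemize}
\item The point $x$ is singular on $\Gamma$ or on $D$. It moves in dimension at most $n-2$, and we have $n-1$ conditions.
\item The point $x$ is smooth on $\Gamma$, and the differentials of the sections are dependent. It moves in dimension $n$, and we have $n+1$ conditions.
\item The point $x\in D$ is smooth on $\Gamma$ and $D$, and the differentials are dependent on $T_xD$. It moves in dimension $n-1$, and we have $n$ conditions.
\end{itemize}
In each case the number of conditions exceeds the dimension. For large $m$, the space $H$ separates $1$-jets at any $n$ points. So the tuples with $n$ distinct bad points have codimension at least $n$.

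Next, cover $\Gamma$ by finitely many affine open sets $U=\{\sigma\ne0\}$, with $\sigma\in H^0(L_0)$. Fix one of them. The spaces $H_m=H^0(L_0^m)/\sigma^m$ increase with $m$, and their union is $\O(U)$. Let $H_{m,x}\subset H_m$ be the hyperplane of functions vanishing at $x$, and put
\[
B_{m,x}=\{f'\in H_{m,x}^{n-1}\mid\nu_x(f',f_n)>T_1\text{ for all }f_n\in H_{m,x}\}.
\]
By Lemma~\ref{semicont}, these are the fibers of a closed cone in a vector bundle over $U$. Let $U_m\subseteq U$ be the open set where $B_{m,x}$ has codimension at least $n+1$ in $H_{m,x}^{n-1}$. Equivalently, $B_{m,x}$ meets some $(n+1)$-dimensional linear subspace only in $0$. This description shows that $U_m\subseteq U_{m+1}$.

By Lemma~\ref{test}, each $x$ belongs to some $U_m$. Here we use that $g\mapsto g'$ is injective on the space in that lemma, since $g'=0$ implies $\nu_x(g)=\infty$. Thus $U_m=U$ for large $m$. The union of the $B_{m,x}$ over $x\in U$ then has codimension at least $(n-1)+(n+1)-n=n$ in $H_m^{n-1}$.
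\end{proof}

\begin{proof}[Proof of Theorem~\ref{curves}]
Choose $L$ and $w_1,\dots,w_n$ as in Proposition~\ref{fibration}. Then $\X$ is the blow-up of $\Gamma$ at the base points, and (i) and (ii) hold. The exceptional divisor $\Sigma$ is a disjoint union of sections of $\X\to Y$. It lies in the open set $\X^*$ of points where $\X\to Y$ is smooth and which do not lie over $D$. Since $L$ is ample, $\Sigma$ meets every component of every $C_y$.

\smallskip
\noindent\emph{Step 1: The stack of limits.}
Let $g$ be the genus of a general $C_y$, and put $N=D\cdot L^{n-1}$. The stack of $N$-pointed stable maps to $\Gamma$ of genus $g$ and degree $L^n$ is a proper algebraic stack with finite diagonal and projective coarse space \cite[Theorem~2.8]{AO}. The same holds for its quotient $\mathcal M$ by the symmetric group $S_N$. The objects of $\mathcal M$ are marked nodal curves with a stable map to $\Gamma$.

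The curves $C_y$ with $y\in Y^\circ$ are embedded in $\Gamma$, so they have no automorphisms as stable maps. They define a closed immersion $Y^\circ\to\mathcal M\times Y^\circ$. Let $\Y$ be the reduced closure of $Y^\circ$ in $\mathcal M\times Y$. It is integral and proper, of dimension $n-1$, and its coarse space is projective. Let $(q\colon\C\to\Y,\mathcal D)$ be the universal marked curve. The universal map factors through a morphism
\[
\rho\colon\C\to\X\times_Y\Y .
\]
It suffices to verify the hypotheses of Lemma~\ref{cover} for $\Y$, with $s$ and $h$ bounded.

\smallskip
\noindent\emph{Step 2: The fibers of $\C$.}
Let $\xi$ be a point of $\Y$ over $y\in Y$. Choose a morphism $S=\Spec k[[\tau]]\to\Y$ which sends the closed point to $\xi$ and the generic point into $Y^\circ$. The surface $\C_S$ is normal. Over the smooth locus of $\X_S\to S$, which is a regular surface, $\rho_S$ is proper and birational. It is therefore an isomorphism over the generic points of $C_y$.

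So each component of $C_y$ is the birational image of exactly one component of $\C_\xi$. Call these the \emph{main components}. The other components are contracted. Let $B$ be their union, and let $P\subset B$ be the set of points where $B$ meets the main components.

No component is contracted to a point of $\X^*$. Indeed, the exceptional curve over such a point would be a tree of rational curves, as one sees by resolving $\C_S$ and factoring into blow-ups of points. This tree would carry no marking and would meet the rest of $\C_\xi$ in one point, contrary to stability. Thus $\rho$ is an isomorphism over $\X^*$ on each fiber. By flatness, it is an isomorphism over $\X^*\times_Y\Y$.

We now bound $B$. On a component of geometric genus $g_j$, the degree of $\omega_{\C_\xi}(\mathcal D)$ is $2g_j-2$ plus the number of special points on its normalization. Each good point of $C_y\cap D$ is a limit of markings, by Hensel's lemma. So the point above it on the main component is a marking or a node. In the notation of Lemma~\ref{adjunction}, the total degree on the main components is thus at least $\sum(2g_j-2)+N_0$. The degree on all of $\C_\xi$ is
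\[
2g-2+N=(K_\Gamma+(n-1)L+D)\cdot L^{n-1}.
\]
Lemma~\ref{adjunction} and Proposition~\ref{fibration} now give
\begin{equation}\label{contracted}
\deg\bigl(\omega_{\C_\xi}(\mathcal D)|_B\bigr)\le(n-1)T_1 .
\end{equation}

\smallskip
\noindent\emph{Step 3: The stabilizers.}
Mark $B$ by $P$ and $\mathcal D\cap B$. By \eqref{contracted}, it is a disjoint union of boundedly many stable pointed curves, with bounded genera and boundedly many markings. The stacks of such curves are of finite type over $\Z$ and have finite unramified diagonal \cite{Knu}. Hence there are positive integers $s$, $b$ and $h_0$, depending only on $n$, such that:
\begin{itemize}
\item at most $s$ automorphisms of $B$ fix $P$ pointwise and preserve $\mathcal D\cap B$;
\item the line bundle $\omega_{\C_\xi}(\mathcal D)^{b}|_B(-P)$ is very ample, has no $H^1$, and has at most $h_0$ independent sections.
\end{itemize}
An automorphism of the stable map $\xi$ is the identity on the main components. The same holds for an infinitesimal automorphism, because the map is generically an immersion on these components. So $\Y$ is a Deligne--Mumford stack. Its stabilizer at $\xi$ acts faithfully on $B$ and has order at most $s$.

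\smallskip
\noindent\emph{Step 4: A faithful bundle of bounded rank.}
Put $\mathcal L=\omega_{\C/\Y}(\mathcal D)^b\otimes\rho^*L^a$. For large $a$, this line bundle has positive degree on all components of all fibers, and it has no $H^1$ on the union of the main components. By Step~3 it then has no $H^1$ on any fiber. So $\mathcal E=q_*\mathcal L$ is a vector bundle, with fibers $H^0(\C_\xi,\mathcal L)$. Its rank $\varepsilon$ need not be bounded.

Let $v$ be an integer larger than the degree of $\mathcal L$ on the fibers. The divisor $v\Sigma$ is finite and flat over $Y$, and $\rho$ is an isomorphism near it. Restriction to $v\Sigma$ thus gives a map
\[
\mathrm{res}\colon\mathcal E\to Q_\Y ,
\]
where $Q_\Y$ is the pullback of a vector bundle $Q$ on $Y$. Explicitly, $Q$ is the direct image of $(\omega_{\X^*/Y}^b\otimes L^a)|_{v\Sigma}$.

Every main component meets $\Sigma$. So the kernel of $\mathrm{res}$ on the fiber at $\xi$ consists of the sections which vanish on all main components. This kernel is $H^0(B,\mathcal L|_B(-P))$. Since $\rho^*L$ is trivial on $B$, Step~3 shows that the kernel has dimension at most $h_0$ and that the stabilizer of $\xi$ acts faithfully on it.

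Put $j=\varepsilon-h_0-(n-1)$. If $j\le0$, let $\mathcal F=\mathcal E$. Otherwise, choose $l$ such that $Q^\vee(l)$ is globally generated, and take a general map $Q\to\O_Y(l)^{\oplus j}$. At a given point $\xi$, the map $\mathrm{res}$ has rank at least $\varepsilon-h_0$. The choices for which the composite
\[
\mathcal E\to\O_Y(l)^{\oplus j}_\Y
\]
is not surjective at $\xi$ therefore have codimension at least $\varepsilon-h_0-j+1=n$. As $\dim\Y=n-1$, the general composite is surjective everywhere. Let $\mathcal F$ be its kernel.

In both cases $\mathcal F$ is a vector bundle of rank at most $h_0+n-1$. Each of its fibers contains the kernel of $\mathrm{res}$, so the stabilizers act faithfully on it. Lemma~\ref{cover} proves (iii), with $c(n)=(s!)^{n(h_0+n)}$.
\end{proof}

\section{Proof of main theorem}\label{sec5}

Put $d(0)=d(1)=1$, and $d(n)=c(n)\,d(n-1)$ for $n\ge2$.

\subsection{Semistable towers}

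\begin{thm}[Semistable alterations of bounded degree]\label{main}
Let $X$ be a projective variety of dimension $n$ over an algebraically closed field, and let $Z\subsetneq X$ be closed. Then there are a semistable tower $X_n\to\cdots\to X_0$ and a generically \'etale alteration $X_n\to X$ of degree at most $d(n)$, such that the inverse image of $Z$ is contained in $\Delta_n$.
\end{thm}

\begin{proof}
We use induction on $n$. For $n\le1$, take the normalization of $X$, marked by the points over $Z$.

Let $n\ge2$. Enlarge $Z$ to the support of an ample divisor, and apply Theorems~\ref{bounded} and~\ref{curves}. Let $Z'\subsetneq Y'$ be the inverse image of $Y\setminus Y^\circ$. By induction, there are a semistable tower $X_{n-1}\to\cdots\to X_0$ and a generically \'etale alteration $X_{n-1}\to Y'$ of degree at most $d(n-1)$, such that $\Delta_{n-1}$ contains the inverse image of $Z'$.

Let $(X_n\to X_{n-1},H_n)$ be the pullback of the marked nodal curve over $Y'$. The scheme $X_n$ is integral, since it is flat over $X_{n-1}$ with smooth connected generic fiber. It comes with a morphism $X_n\to\Gamma\to X$.

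Over $X_{n-1}\setminus\Delta_{n-1}$, the family $X_n$ is a base change of the smooth family over $Y^\circ$, and $H_n$ is the inverse image of $Z$. We therefore obtain a semistable tower with the required boundary. Since $\X\to X$ is birational, $X_n\to X$ is generically \'etale, of the same degree as $X_{n-1}\to Y$. This degree is at most $d(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intromain}]
By Chow's lemma and a blow-up, we may assume that $X$ is quasi-projective and that $Z$ is the support of a Cartier divisor. Let $\overline X$ be a projective closure. Apply Theorem~\ref{main} to $\overline X$ and the closure of $Z$.

The pair $(X_n,\Delta_n)$ is toroidal by Theorem~\ref{toroidal}\,(1). Resolve it by Theorem~\ref{toroidal}\,(2), and let $X'$ be the inverse image of $X$. The inverse image of $Z$ has pure codimension one and lies in a simple normal crossing divisor. It is therefore a simple normal crossing divisor itself.
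\end{proof}

\subsection{Large characteristic}

\begin{proof}[Proof of Theorem~\ref{largep}]
We follow the induction of \cite{AdJ}. As above, it suffices to treat projective $X$, and to arrange that the inverse image of $Z$ lies in a simple normal crossing divisor. The case $n\le1$ is clear.

Let $n\ge2$. Enlarge $Z$ to an ample divisor, and apply Theorems~\ref{bounded} and~\ref{curves}. Let $K$ be the Galois closure of $k(Y')/k(Y)$, with group $G$. Then $G$ embeds in the symmetric group on $c(n)$ letters, and $c(n)<p$. Hence $|G|$ is prime to $p$.

Choose a normal projective $G$-equivariant model $Y''$ of $K$ dominating $Y'$. By induction, there is a birational morphism $Y_1\to Y''/G$ from a smooth projective variety with the following property. Some simple normal crossing divisor on $Y_1$ contains the inverse images of $Y\setminus Y^\circ$ and of the branch locus of $Y''\to Y''/G$.

Let $Y_2$ be the normalization of $Y_1$ in $K$. By Abhyankar's lemma, $Y_2$ and the inverse image of this divisor form a toroidal pair. The variety $Y_2$ maps to $Y'$. Let $C\to Y_2$ be the pullback of the family of stable maps. By Theorem~\ref{toroidal}\,(1), $C$ is toroidal, with boundary containing the inverse image of $Z$.

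The group $G$ acts on this family over the inverse image of $Y^\circ$. The action extends over $Y_2$, because $Y_2$ is normal and the stack of stable maps has finite diagonal. The morphism $C\to X$ is invariant, and $C/G\to X$ is birational. Now apply parts (3) and (2) of Theorem~\ref{toroidal}, in this order.
\end{proof}

\end{document}
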